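\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,a4wide,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ang}[1]{\langle#1\rangle}
\newcommand{\scal}[2]{(\,#1\,|\,#2\,)}
\newcommand{\im}{\mathrm{i}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[The Fefferman--Phong inequality for H\"older symbols]{The critical order in the Fefferman--Phong inequality\\ for symbols of H\"older regularity}
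\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fefferman--Phong inequality, limited smoothness, type $1,1$, paradifferential operators, Hopf--Lax formula}

\begin{document}
\begin{abstract}
This paper concerns the critical order $\gamma_n(s)$ below which every non-negative symbol on $\Rn$, of class $C^s$ in $x$, gives an operator that is bounded from below. On the line it is determined for all $1<s\le4$. Its graph is an infinite staircase, with horizontal steps at the heights $4/3$, $6/5$, $8/7,\dots$, and for every $s<2$ it lies above the order $4s/(s+4)$ given by symbol smoothing. The critical order is also shown to depend on the dimension: it always exceeds $1$, but for $s$ near $1$ the excess is comparable to $(s-1)/n$. The bounds carry over to the gain of derivatives for paradifferential operators of type $1,1$. A main tool is an operator version of Young's inequality for conjugate convex functions.
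\end{abstract}
\maketitle

\section{Introduction}
For smooth symbols the basic result on lower bounds is the theorem of C.~Fefferman and D.~H.~Phong \cite{FP}: whenever $0\le a\in S^2_{1,0}$, there is a constant $C$ such that
\begin{equation}\label{FP-eq}
 \Re\scal{a(x,D)u}{u}\ge-C\|u\|^2\quad\text{for all } u\in\mathcal S(\Rn).
\end{equation}
Symbols that come from non-linear equations have only finite smoothness in $x$, however, and paradifferential regularisation turns them into symbols of type $1,1$. It is then natural to ask for which orders \eqref{FP-eq} survives.

For $s=j+\alpha$ with $j\in\mathbb N$ and $0<\alpha\le1$, write $C^s$ for the H\"older space $C^{j,\alpha}(\Rn)$. A symbol belongs to $C^sS^d$ if, for all multiindices $\beta$,
\begin{equation}
 \|\partial_\xi^\beta a(\cdot,\xi)\|_{C^s}\le C_\beta(1+|\xi|)^{d-|\beta|}.
\end{equation}
The object of study is the \emph{critical order}
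\begin{equation}
 \gamma_n(s)=\sup\{\,d\mid\text{\eqref{FP-eq} holds for every scalar $a\ge0$ in $C^sS^d(\Rn\times\Rn)$}\,\}.
\end{equation}

The first result determines it on the line. For $1<s\le4$, let $k$ be the even integer for which $k\le 2s/(s-1)<k+2$. Then (Theorem~\ref{line-thm})
\begin{equation}\label{Gamma-eq}
 \gamma_1(s)=\Gamma(s):=\min\Bigl(\frac{k}{k-1},\ \frac{(k+2)s}{s+k+2}\Bigr).
\end{equation}
The function $\Gamma$ is continuous, and it has infinitely many intervals of constancy, which accumulate at $s=1$:
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|ccccccc}
s&[2,4]&[\frac{12}{7},2]&[\frac32,\frac{12}{7}]&[\frac{24}{17},\frac32]&[\frac43,\frac{24}{17}]&[\frac{40}{31},\frac43]&\dots\\ \hline
\Gamma(s)&\frac{4s}{s+4}&\frac43&\frac{6s}{s+6}&\frac65&\frac{8s}{s+8}&\frac87&\dots
\end{array}
\]
So the smoothness required for \eqref{FP-eq} is a discontinuous function of the order. For example, $C^{12/7}$ suffices for all $d<4/3$, whereas not even $C^2$ suffices for any $d>4/3$.

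The second result concerns higher dimensions. For all $n$ and $1<s<2$,
\begin{equation}\label{alln-eq}
 1+\frac{s-1}{4n+s-1}\le\gamma_n(s)\le\Gamma(s).
\end{equation}
The decay of the left-hand side with $n$ is a true feature of the problem. In fact there are absolute constants $s_0>1$ and $C$ such that (Theorem~\ref{dim-thm})
\begin{equation}\label{dim-eq}
 \frac{s-1}{5n}\le\gamma_n(s)-1\le C\,\frac{s-1}{n}\qquad\text{for } n\ge1,\ 1<s\le s_0 .
\end{equation}
Thus the critical order depends on the dimension, in contrast to the smooth case, and for such $s$ its infimum over all dimensions is exactly $1$.

Some questions are left open. The borderline order $d=\gamma_1(s)$ is not treated for $s<2$, the exact value of $\gamma_n(s)$ is not found for $n\ge2$ and $s<2$, and $s_0$ is not computed.

\subsection{On known lower bounds}
For smooth symbols of order $1$, \eqref{FP-eq} is the sharp G{\aa}rding inequality of L.~H\"ormander \cite{H66}. A paradifferential version was proved by J.-M.~Bony \cite{Bon81}. It was improved to a gain of $s/2$ derivatives, for $s\le2$, in H\"ormander's work \cite{H88} on type $1,1$-operators. A general definition of such operators, and an account of their theory, has been given by J.~Johnsen \cite{J}.

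Symbol smoothing yields the order $2s/(s+2)$; see M.~Taylor \cite{Tay}. The Fefferman--Phong inequality under weak regularity assumptions was studied by Bony \cite{Bon99} and D.~Tataru \cite{Tat}, and later by N.~Lerner and Y.~Morimoto \cite{LM} and A.~Boulkhemair \cite{Bou}. For Melin's inequality see F.~H\'erau \cite{Her}. From the work of Bony and Tataru one has
\begin{equation}\label{known-eq}
 \gamma_n(s)\ge\frac{4s}{s+4}\qquad\text{for } s\le4,
\end{equation}
and this appears to be the best bound in the literature. It is improved by \eqref{Gamma-eq} for all $1<s<2$, and by \eqref{alln-eq} in every dimension at least for $1<s\le4/3$. The range $2\le s\le4$, where equality holds in \eqref{known-eq}, is included for completeness; no novelty is claimed for it.

\subsection{Remarks on the proofs}
A non-negative symbol of the form $V(x)+p(\xi)$ gives a non-negative operator, however rough $V$ and $p$ are. So only the mixed derivative $\partial_x\partial_\xi a$ can destroy positivity. It turns out that a \emph{constant} mixed derivative is harmless too: for every real matrix $M$,
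\begin{equation}\label{Young-eq}
 V(x)+p(\xi)\ge Mx\cdot\xi\quad\Longrightarrow\quad V(x)+p(D)\ge\Re(Mx\cdot D);
\end{equation}
see Proposition~\ref{Young-prop}. The new lower bounds come from perturbations of \eqref{Young-eq}. They are proved by pairing a continuity equation with the Hopf--Lax solution of a Hamilton--Jacobi equation. This device is borrowed from optimal transport \cite{BB,OV}, as is the monotonicity argument in Lemma~\ref{split-lem}. The distinction between elliptic, non-degenerate and degenerate boxes in Proposition~\ref{peak-prop} follows \cite{FP}.

The steps in \eqref{Gamma-eq} have a simple origin. The worst mixed term is $x\xi^2$. Since $|\partial_xa|\le Ca^{1-1/s}$, its presence forces $a$ to grow at least like $|\xi|^{2s/(s-1)}$. But a smooth non-negative function of $\xi$ can only vanish to \emph{even} order.

Section~\ref{prep-sect} contains the reduction to a semi-classical problem, and Section~\ref{cex-sect} the counter-examples. Sections~\ref{prel-sect} and~\ref{line-sect} treat the line, Section~\ref{dim-sect} general dimensions. The consequences for type $1,1$-operators are drawn in Section~\ref{para-sect}.

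\section{Notation and preparations}\label{prep-sect}
The norm of $L_2$ is $\|\cdot\|$, the spectrum of $u$ is $\supp\hat u$, and $\ang{x}=(1+|x|^2)^{1/2}$. For an interval or a ball $I$, the concentric dilate by the factor $c$ is $cI$. Symbols are real, although the terms of their series expansions may be complex. For $u\in\mathcal S(\Rn)$ set
\[
 q(a,u)=\Re\scal{a(x,D)u}{u},\qquad q_h(a,u)=\Re\scal{a(x,hD)u}{u}.
\]
Translations in $x$ and $\xi$ are used freely. The substitution $u(x)\mapsto\overline{u(-x)}$ replaces $a(x,\xi)$ by $a(-x,\xi)$ in these forms and preserves the spectrum.

If $J$ is a ball of radius $w$ and $b(x,\xi)$ is smooth for $\xi\in2J$, a cut-off and a Fourier expansion give
\begin{equation}\label{series-eq}
 b(x,\xi)=\sum_{m\in\mathbb Z^n}b_m(x)e^{\im m\cdot\xi/w}\quad\text{for }\xi\in J.
\end{equation}
Here the supremum, Lipschitz constant or $C^s$-norm of $b_m$ is at most $C_N\ang{m}^{-N}$ times the corresponding bound for $w^{|\beta|}\partial^\beta_\xi b(\cdot,\xi)$ with $|\beta|\le N$, $\xi\in2J$. In particular, when $u$ has spectrum in $J$,
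\begin{equation}\label{opbound-eq}
 \|b(x,D)u\|_{L_2(I)}\le C\|u\|\max_{|\beta|\le n+1}\ \sup_{I\times2J}w^{|\beta|}|\partial_\xi^\beta b|.
\end{equation}

\subsection{The semi-classical problem}
A family of symbols is called \emph{$s$-bounded} if they vanish for $\xi$ outside a fixed ball and each $\partial_\xi^\beta a(\cdot,\xi)$ is uniformly bounded in $C^s$. Let $L(s,\gamma)$ denote the statement that, uniformly in every $s$-bounded family of symbols $a\ge0$,
\[
 q_h(a,u)\ge-Ch^\gamma\|u\|^2\quad\text{for } 0<h\le1,\ u\in\mathcal S(\Rn).
\]

\begin{lem}\label{dyadic-lem}
If $\gamma<\sigma:=\min(s,2)$ and $L(s,\gamma)$ holds, then $\gamma_n(s)\ge\gamma$.
\end{lem}
\begin{proof}
Let $0\le a\in C^sS^d$. Take a real dyadic partition $1=\sum_{j\ge0}\varphi_j(\xi)^2$, with $\varphi_j$ supported where $2^{j-1}\le|\xi|\le2^{j+1}$ for $j\ge1$. The symbols $2^{-jd}a(x,2^j\xi)$, cut off to an annulus, are $s$-bounded. Hence
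\begin{equation}\label{diag-eq}
 q(a,\varphi_j(D)u)\ge-C2^{j(d-\gamma)}\|\varphi_j(D)u\|^2.
\end{equation}
By \eqref{series-eq}, $a\varphi_j^2=2^{jd}\sum_mf_m(x)g_m(\xi)$ with $\supp g_m\subset\supp\varphi_j$ and $\sum\|f_m\|_{C^s}\|g_m\|_\infty\le C$. So $a(x,D)-\sum_i\varphi_i(D)a(x,D)\varphi_i(D)$ is the sum of the operators
\[
 R_j=2^{jd}\sum_m\sum_{|i-j|\le1}[f_m,\varphi_i(D)]\varphi_i(D)g_m(D).
\]
Taylor's formula in the kernel gives $[f,\varphi_i(D)]=\im\nabla f\cdot(\nabla\varphi_i)(D)+O(2^{-i\sigma}\|f\|_{C^s})$. The leading terms cancel because $\sum\varphi_i\nabla\varphi_i=0$, so $\|R_j\|\le C2^{j(d-\sigma)}$. For $d=\gamma$ summation gives \eqref{FP-eq}.
\end{proof}

\begin{lem}\label{smooth-lem}
$L(s_1,\gamma')$ implies $L(s,\gamma)$ when $1<s\le s_1$ and $\frac1\gamma-\frac1s=\frac1{\gamma'}-\frac1{s_1}$.
\end{lem}
\begin{proof}
Let $E=h^\gamma$ and $\ell=E^{1/s}$. Take $\chi\in C_0^\infty$ real, even and equal to $1$ near $0$. Then $\chi(\ell D_x)a-a$ is $O(E)$ together with its $\xi$-derivatives. Adding $CE$ times a cut-off function of $\xi$ to $\chi(\ell D_x)a$, one obtains a symbol $a_\ell\ge0$ with $|q_h(a-a_\ell,u)|\le CE\|u\|^2$. For $\lambda=\ell^{1-s/s_1}$ the symbols $a_\ell(\lambda x,\xi)$ are $s_1$-bounded. This dilation replaces $h$ by $h/\lambda=E^{1/\gamma'}$.
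\end{proof}

\begin{lem}\label{square-lem}
If $b$ runs through an $s$-bounded family, $1<s\le2$, then $q_h(b^2,u)\ge-Ch^s\|u\|^2$.
\end{lem}
\begin{proof}
Write $b(x,hD)u(x)=\int\beta(x,z)u(x+hz)\,dz$. Then $\overline{\beta(x,z)}=\beta(x,-z)$, and $\|\beta(\cdot,z)\|_{C^s}$ decays rapidly. With $f=\beta(\cdot,z)\beta(\cdot,z')$, the difference $q_h(b^2,u)-\|b(x,hD)u\|^2$ equals
\[
 \tfrac12\iiint\bigl(f(x)-f(x+hz)-f(x+hz')+f(x+hz+hz')\bigr)u(x+hz+hz')\overline{u(x)}\,dx\,dz\,dz'.
\]
The second difference is $O(h^s(|z|+|z'|)^s\|f\|_{C^s})$.
\end{proof}

\subsection{Cuts and negligible terms}\label{cut-ssect}
Fix a real, even $\psi\in C_0^\infty(\{|\xi|<1\})$ with $\|\psi\|=1$. A \emph{$\xi$-cut of width $w$} and an \emph{$x$-cut of length $\ell$} decompose $u$ into the respective pieces
\[
 u_\nu=w^{-n/2}\psi\bigl(\tfrac{D-\nu}{w}\bigr)u,\qquad
 u^y=(2\pi\ell)^{-n/2}\hat\psi\bigl(\tfrac{x-y}{\ell}\bigr)u .
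\]
One has $\int\|u_\nu\|^2d\nu=\int\|u^y\|^2dy=\|u\|^2$, and
\begin{equation}\label{cut-eq}
 \int q(a,u_\nu)\,d\nu=q(a',u),\qquad\int q(a,u^y)\,dy=q(a'',u).
\end{equation}
Here $a'$ is the convolution of $a$ in $x$ with the even probability density $(w/2\pi)^n\hat\psi(wx)^2$, and $a''$ is the convolution in $\xi$ with $\ell^n\psi(\ell\xi)^2$. For $a=f(x)g(\xi)$ this is seen from the kernels, and the general case follows from \eqref{series-eq}. A cut \emph{costs} $E$ if the right-hand side in \eqref{cut-eq} is at most $q(a,u)+E\|u\|^2$. A lower bound for the pieces then gives one for $u$, with the additional loss $E$. For $q_h$, widths and spectra refer to $hD$. Thus for $s$-bounded symbols with $s\le2$ the two cuts cost $C(h/w)^s$ and $C(h/\ell)^2$.

In Sections~\ref{prel-sect}--\ref{dim-sect} small powers of $h$ may be lost. A small $\eta>0$ is fixed, $h$ is small, and
\[
 K=h^{-\eta}.
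\]
Constants, also in $\lesssim$ and $\approx$, may depend on $\eta$ but not on $h$. Exponents of $K$ do not depend on $\eta$. All sizes of intervals and coefficients, and all Lipschitz constants, will be $O(h^{-C})$.

A function $u$ with $\|u\|=O(h^{-C})$ is said to \emph{live on} the ball $I$ if, for a fixed $\theta<1$, the $L_2$-norm of $\ang{x}u$ outside $\theta I$ is $O(h^\infty)$. For such $u$, \emph{terms $O(h^\infty)$ are omitted from the estimates}, so symbols may be modified for $x\notin I$. The pieces of an $x$-cut live on balls of diameter $K\ell$, and their spectra are enlarged by at most $1/\ell$. Only a bounded number of successive cuts is made under this convention, so the omitted terms add up to $O(h^\infty)$. This applies to the first $x$-cut of an arbitrary $u$ as well: the errors for $u^y$ are then $O(h^\infty)\ell^{-n}\|\ang{(x-y)/\ell}^{-n}u\|^2$, which integrates to $O(h^\infty)\|u\|^2$.

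\section{Counter-examples}\label{cex-sect}
Both examples are obtained by dilating a fixed model symbol.

\begin{lem}\label{transfer-lem}
For small $h$, let $a_h(x,\xi)$ be polynomials in $\xi$ of bounded degree, with coefficients bounded in $C^s(\{|x|\le1\})$, and let $a_h\ge0$ for $|x|,|\xi|\le1$. Let $u_h$ be the $L_2$-normalisation of $u(h^{\kappa_1-1}x_1,\dots,h^{\kappa_n-1}x_n)$, where $u\in C_0^\infty$ and $0<\kappa_j<1$. If $q_h(a_h,u_h)\le-ch^\gamma$ with $c>0$, then $\gamma_n(s)\le\gamma$.
\end{lem}
\begin{proof}
Take $\chi,\chi_1\ge0$ in $C_0^\infty(\{|\xi|<\frac14\})$ with $\chi_1=1$ near $0$ and $\chi=1$ on $\supp\chi_1$. For a unit vector $e$ let
\[
 a(x,\xi)=\sum_{j\ge j_0}2^{jd}\chi(x)\chi(2^{-j}\xi-e)\,a_{2^{-j}}(x,2^{-j}\xi-e).
\]
The terms have disjoint supports, so $0\le a\in C^sS^d$. With $h=2^{-j}$, put $v_j=e^{\im2^je\cdot x}\chi_1(hD)u_h$. Since $\|\chi_1(hD)u_h-u_h\|=O(h^\infty)$, one has $\|v_j\|\to1$ and $q(a,v_j)\le-\frac c22^{j(d-\gamma)}$ for large $j$. So \eqref{FP-eq} fails when $d>\gamma$.
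\end{proof}

\subsection{An example based on the Airy function}
\begin{prop}\label{Airy-prop}
For all $n\ge1$, $s>1$ and even $k\ge4$,
\begin{equation}\label{Airy-eq}
 \gamma_n(s)\le\max\Bigl(\frac k{k-1},\frac{ks}{s+k}\Bigr).
\end{equation}
Consequently $\gamma_n(s)\le\Gamma(s)$ for $1<s\le4$.
\end{prop}
\begin{proof}
It suffices to treat $n=1$, as one can add variables on which the symbol does not depend. Take $0\ne W\in C_0^\infty(\,]0,\infty[\,)$ with $0\le W(x)\le x^2$. The symbol $(\xi^2+x)^2-W(x)$ is non-negative, and its form is $\|(D^2+x)u\|^2-\int W|u|^2dx$.

Now $(D^2+x)\Ai=0$, with $\Ai$ bounded and $|\Ai'|\le C\ang{x}^{1/4}$. So if $\chi\in C_0^\infty$ equals $1$ near $0$, then $u=\chi(x/R)\Ai(x)$ fulfils $\|(D^2+x)u\|^2=O(R^{-1/2})$. The form is therefore negative for large $R$. It remains so when $\delta\xi^k$ is added, for a small $\delta>0$.

Let $\sigma=k/(k-2)$. Since $2|x|\xi^2\le\delta\xi^k+C|x|^\sigma$, there is a smooth $V$, equal to $x^2-W$ on $\supp u$ and to $C|x|^\sigma$ for large $|x|$, such that
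\[
 b=\delta\xi^k+\xi^4+2x\xi^2+V(x)\ge0,\qquad q(b,u)<0.
\]
Let $\gamma$ be the right-hand side of \eqref{Airy-eq}, and put $w=h^{\gamma/k}$, $\ell=h/w$ and $a_h=w^kb(x/\ell,\xi/w)$. The coefficient of $x\xi^2$ in $a_h$ is $2w^{k-1}/h\le2$. The norm of $w^kV(x/\ell)$ in $C^s([-1,1])$ is $O(w^k\ell^{-\max(s,\sigma)})$. This is bounded, for $w^k\le\ell^\sigma$ means $\gamma\ge k/(k-1)$, and $w^k\le\ell^s$ means $\gamma\ge ks/(s+k)$. Hence Lemma~\ref{transfer-lem} gives \eqref{Airy-eq}.

The first entry in \eqref{Airy-eq} is the maximum precisely when $k\le2s/(s-1)$. So the last claim follows by using the integer $k+2$ from \eqref{Gamma-eq}, and also $k$ if $k\ge4$.
\end{proof}

\subsection{Loss of order in high dimensions}
The next example starts from the operators $\sgn x$ and $\sgn D$, which also underlie the phase space Bell inequalities of \cite{AMRS}.

\begin{prop}\label{high-prop}
There are $s_0>1$ and $C$ such that $\gamma_n(s)\le1+C(s-1)/n$ for all $n\ge2$ and $1<s\le s_0$.
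\end{prop}
\begin{proof}
\emph{Step 1: a model in two variables.} Let $(t,x)\in\R^2$ have the dual variables $(\tau,\xi)$. For functions $f$, $g$, $\varphi$ with values in $[-1,1]$, consider
\[
 b_0=\tau^2+2\tau\bigl(f(x)+g(\xi)\bigr)+4+2\varphi(t)\bigl(f(x)-g(\xi)\bigr).
\]
This is non-negative, for the convex function $(f+g)^2-2\varphi(f-g)$ of $(f,g)$ is at most $4$ at the corners of $[-1,1]^2$.

First take $f=g=\sgn$, and set $A=\frac12(\sgn x+\sgn D_x)$ and $B=\frac12(\sgn x-\sgn D_x)$. Then $A^2+B^2=1$ and $AB=-BA$, and the operator with symbol $b_0$ is
\[
 (D_t+2A)^2+4B^2+4\varphi(t)B .
\]
If $Bv=0$, then $(1\pm\sgn x)v$ has both its support and its spectrum in a half-line, so it vanishes. Hence $B$ is injective. On the other hand $\|Bv\|/\|v\|$ is arbitrarily small for Gaussians centred far inside the quadrant $x,\xi>0$. So the spectrum of $B$ contains a number $\beta$ with $0<|\beta|<\frac12$.

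Let $\omega=4\sqrt{1-\beta^2}$, $\varphi(t)=-\sgn(\beta)\cos\omega t$ and $u=\chi(t)e^{-2\im tA}v$, where $\chi\in C_0^\infty$ and $\|\chi\|=\|v\|=1$. By the anti-commutation,
\[
 \scal{Be^{-2\im tA}v}{e^{-2\im tA}v}=\scal{\cos(4t\sqrt{1-B^2})Bv}{v}.
\]
So as $\|(B-\beta)v\|\to0$, the form at $u$ tends to $\|\chi'\|^2+4\beta^2-4|\beta|\int|\chi|^2\cos^2\omega t\,dt$. For a widely dilated $\chi$ this is close to $4\beta^2-2|\beta|<0$.

By approximation the form is still negative for some $u\in\mathcal S(\R^2)$ with $\mathcal F_{x\to\xi}u$ supported in a disc $t^2+\xi^2\le R^2$, and with $f=g=\tanh(N\,\cdot)$ for a large $N$. Approximate $g$ and $\varphi$ on $[-2R,2R]$ by polynomials $g_1$ and $\varphi_1$, and set
\begin{gather*}
 p(t,\xi)=4-2\varphi_1(t)g_1(\xi)+\delta+\bigl((t^2+\xi^2)/2R^2\bigr)^{N'},\\
 b_1=\tau^2+2\tau\bigl(f(x)+g_1(\xi)\bigr)+2\varphi(t)f(x)+p(t,\xi).
\end{gather*}
Choose $\delta>0$ small, then the approximations close, then $N'$ large. This gives $b_1\ge0$ on $\R^4$ and $q(b_1,u)<0$.

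\emph{Step 2: distribution of $t$ over $m=n-1$ variables.} Let $y_1,\dots,y_m$ have the dual variables $\eta_j$. For $\theta>0$ put
\[
 \tau_j=(\eta_j-y_j)/\theta,\qquad t=\theta\sum y_j,\qquad t'=\theta\sum\eta_j=t+\theta^2\sum\tau_j .
\]
With new parameters $\delta$, $N$ let
\[
 b=\tau_1^2+2\tau_1f(x)+2\tau_mg_1(\xi)+2\varphi(t)f(x)+p(t',\xi)+\delta(1+\tau_1^2+g_1^2)+N\sum_{j<m}(\tau_{j+1}-\tau_j)^2.
\]
The first five terms differ from $b_1$, evaluated at $t'$ and $\tau_1$, by $2(\tau_m-\tau_1)g_1+O(\theta^2\sum|\tau_j|)$. So for given $\delta>0$ one has $b\ge0$ when $N$ is large and $\theta$ is small.

After conjugation by $e^{\im|y|^2/2}$ and the substitution $t_j=\theta y_j$, each $\tau_j$ acts as $D_{t_j}$. Apply the form to $u(t_1+\dots+t_m,x)\chi(t_2,\dots,t_m)$, with $\chi$ normalised and widely dilated. As $\theta\to0$, the value comes arbitrarily close to $q(b_1,u)+O(\delta)$. Hence the parameters can be fixed so that $b\ge0$ and $q(b,U)<0$ for some $U\in C_0^\infty(\Rn)$.

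Rename $(x,y)$ as $X=(X_0,\dots,X_m)$, with dual variable $\Xi$. Then $b=V(X)+P(\Xi)+c(X,\Xi)$. Here $V$ is smooth, $P$ is a polynomial of degree at most $N_0$, and $c$ is a linear combination of
\begin{equation}\label{mixed-eq}
 X_i\Xi_j\quad(i,j\ge1,\ |i-j|\le1),\qquad f(X_0)\Xi_1,\qquad X_m\Xi_0^l\quad(1\le l\le N_0).
\end{equation}
The essential point is that $N_0$ does not depend on $n$.

\emph{Step 3: dilation.} Let $\sigma=s-1$, $\varepsilon=3N_0\sigma/m$ and $\gamma=1+\varepsilon$. Put $x_j=h^{1-\kappa_j}X_j$ and $\xi_j=h^{\kappa_j}\Xi_j$, where
\[
 \kappa_0=3\sigma,\qquad\kappa_j=2\sigma+(j-1)\varepsilon\quad\text{for }j\ge1.
\]
Fix $s_0$ so that $N_0(3N_0+3)\sigma<1$ for $s\le s_0$. Then $h^\gamma P(\Xi)$ has bounded coefficients as a polynomial in $\xi$. After multiplication by $h^\gamma$, the terms in \eqref{mixed-eq} have coefficients with $C^s$-norms of the sizes
\[
 h^{\varepsilon+\kappa_i-\kappa_j},\qquad h^{\gamma-s(1-3\sigma)-2\sigma},\qquad h^{\varepsilon+\kappa_m-3l\sigma}.
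\]
All these exponents are non-negative.

Take $R$ with $\supp U\subset[-R,R]^n$, and $\Theta\in C_0^\infty(\R)$ with $\Theta(r)=r$ for $|r|\le R+1$. Let $\tilde X_j=\Theta(X_j)$ and $d_j=(|x_j|-Rh^{1-\kappa_j})_+$. Let $N_1$ be the largest even integer not exceeding $s/(s-1)$, and define
\[
 a_h=h^\gamma\bigl(V(\tilde X)+P(\Xi)+c(X,\Xi)\bigr)+C\sum_jd_j^s+C|\xi|^{N_1}.
\]
The term $h^\gamma V(\tilde X)$ is bounded in $C^s$ because $s(1-2\sigma)\le\gamma$. For $|x|,|\xi|\le1$, the coefficient bounds above and Young's inequality give
\[
 h^\gamma|c(X,\Xi)-c(\tilde X,\Xi)|\lesssim|\xi|\sum d_j\lesssim\sum d_j^s+|\xi|^{N_1}.
\]
So $a_h\ge h^\gamma b(\tilde X,\Xi)\ge0$ there, when $C$ is large. On the normalised dilate of $U$, the term $|\xi|^{N_1}$ contributes $O(h^{2\sigma N_1})=O(h^{2-2\sigma})=o(h^\gamma)$. The other terms give $h^\gamma q(b,U)/\|U\|^2$. Now Lemma~\ref{transfer-lem} applies.
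\end{proof}

\section{Preliminary lower bounds}\label{prel-sect}
In this section and the next, $n=1$ and $I$, $J$ are compact intervals. The first estimate only sees the size of the mixed derivative.

\begin{lem}\label{crude-lem}
Let $a=V(x)+p(\xi)+\sum f_i(x)g_i(\xi)\ge0$ on $\R\times J$, with $V$ Lipschitz, $p$ continuous and $\sum\Lip f_i\Lip g_i\le t$. If $u\in\mathcal S$ has spectrum in $J$ and $\|u\|=1$, then
\[
 q(a,u)\ge-Ct\log(2+|J|\,\|xu\|).
\]
\end{lem}
\begin{proof}
By changing $V$ and $p$ one can arrange that $f_i(0)=0$ and that all $g_i$ vanish at one point of $J$. Subtraction of $\min_Ja(x,\cdot)$ lowers the form. Afterwards $V=-\min_J(p+\sum f_ig_i)$, so $\Lip V\le t|J|$. A $\xi$-cut of width $|J|/4$ now costs $Ct$, and its pieces have spectra in subintervals of length $|J|/2$.

After $N$ repetitions the pieces $v$ have spectra in intervals of length $W=2^{-N}|J|$. There $\sum|f_i(x)|\sup|g_i|\le tW|x|$, after the same normalisation. Hence $V+tW|x|+p\ge0$, and $q(a,v)\ge-2tW\|xv\|\|v\|$. A cut of width $w$ increases the integral of $\|xv\|^2$ over the pieces by $Cw^{-2}$, so in the end this integral is at most $\|xu\|^2+CW^{-2}$. Altogether $q(a,u)\ge-Ct(N+1+2^{-N}|J|\|xu\|)$, and it remains to choose $N$.
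\end{proof}

If the hypotheses only hold on $I\times J$, and $u$ lives on $I$, one may replace $x$ by the nearest point $\tilde x$ of $I$. With the conventions of Section~\ref{cut-ssect} this gives $q(a,u)\gtrsim-Kt\|u\|^2$.

For $\beta=0$ the next result is a one-dimensional case of \eqref{Young-eq}. It is crucial that the error is quadratic in $\beta$.

\begin{prop}\label{flow-prop}
Let $J=[-W,W]$ and $g(\xi)=\xi+\beta\xi^2$, where $|\beta|W\le\frac18$. Let $V$ be convex with $V'\in g(J)$, let $p$ be continuous, and suppose $a=V(x)+p(\xi)-xg(\xi)\ge0$ on $\R\times J$. Then
\[
 q(a,u)\ge-C\beta^2W^2\|u\|^2\quad\text{for $u\in\mathcal S$ with spectrum in $J$}.
\]
\end{prop}
\begin{proof}
One may assume that $\|u\|=1$ and that the spectrum is interior to $J$. With $G'=g$, let $u_\tau=e^{-\im\tau G(D)}u$ and $\rho_\tau=|u_\tau|^2$. The identity
\[
 \frac{G(\xi)-G(\xi')}{\xi-\xi'}=\frac{g(\xi)+g(\xi')}2-\frac\beta6(\xi-\xi')^2
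\]
gives $\partial_\tau\rho_\tau=-\partial_x\bigl(\Re(\bar u_\tau g(D)u_\tau)+\frac\beta6\rho_\tau''\bigr)$.

Let $f_\tau(x)=\min_y(V(y)+(x-y)^2/2\tau)$ and $F=\partial_xf_\tau$. Since $V$ is convex, $F\in g(J)$, $0\le F'\le1/\tau$ and $\partial_\tau f_\tau=-F^2/2$. Writing $L=g(D)-F$, one obtains
\begin{equation}\label{flow-eq}
 \frac d{d\tau}\int f_\tau\rho_\tau\,dx=\tfrac12\|g(D)u\|^2-\tfrac12\|Lu_\tau\|^2+\frac\beta6\int F\rho_\tau''\,dx .
\end{equation}

To estimate the last term, let $N_\tau=\min(W^2,1/\tau)$ and $\theta=g^{-1}(F)\in J$. Let $\tilde D=D\chi(D/W)$, where $\chi\in C_0^\infty(\,]-2,2[\,)$ has values in $[0,1]$ and equals $1$ on $[-1,1]$. Then $\|[\tilde D,\theta]\|\le C\min(W^2,\Lip\theta)\le CN_\tau$, and
\[
 Lu_\tau=\bigl(1+\beta(\tilde D+\theta)\bigr)(D-\theta)u_\tau+\beta[\tilde D,\theta]u_\tau .
\]
As $\|\beta(\tilde D+\theta)\|\le\frac38$, it follows that $\|(D-\theta)u_\tau\|\le2\|Lu_\tau\|+C|\beta|N_\tau$.

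The spectrum of $\rho_\tau$ lies in $2J$. So in the last integral of \eqref{flow-eq} one may replace $F$ by $\chi(D/2W)F$, whose derivative is $O(N_\tau)$. Moreover $\rho_\tau'=-2\Im(\bar u_\tau(D-\theta)u_\tau)$. Integration by parts therefore gives
\[
 \Bigl|\frac\beta6\int F\rho''_\tau\,dx\Bigr|\le C|\beta|N_\tau\|(D-\theta)u_\tau\|\le\tfrac12\|Lu_\tau\|^2+C\beta^2N_\tau^2 .
\]
Since $\int_0^\infty N_\tau^2d\tau=2W^2$, integration of \eqref{flow-eq} yields
\begin{equation}\label{flow2-eq}
 \int f_T\rho_T\,dx\le\int V|u|^2dx+\tfrac T2\|g(D)u\|^2+C\beta^2W^2 .
\end{equation}

From $a\ge0$ one gets $f_T(x)\ge x^2/2T-p(\xi)$ when $x=Tg(\xi)$ with $\xi\in J$. By the method of stationary phase, $\rho_T(x)=O((T+|x|)^{-\infty})$ for $x/T\notin g(J)$, and the distribution of $x/T$ under $\rho_T\,dx$ tends to that of $g(\xi)$ under $|\hat u|^2d\xi/2\pi$. So for $T\to\infty$,
\[
 \int f_T\rho_T\,dx\ge\frac1{2T}\|(x+Tg(D))u\|^2-\scal{p(D)u}{u}-o(1).
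\]
The claim follows by expanding the square and comparing with \eqref{flow2-eq}.
\end{proof}

From now on an even integer $k\ge4$ is fixed.

\begin{defn}
A \emph{model symbol} on $I\times J$, or on $\R\times J$, is the sum of a continuous function of $\xi$ and a polynomial in $\xi$ of degree at most $k+1$ with Lipschitz coefficients. It has the \emph{twist} $m$, an affine function of $\xi$, if $|\partial_x\partial_\xi a+m(\xi)|\lesssim K$ almost everywhere.
\end{defn}

If $0\in I$ and $0\in J$, the equivalence of norms on polynomials shows that such a symbol can be written as
\begin{equation}\label{model-eq}
 a=V(x)+p(\xi)-xg(\xi)+\sum_{i=1}^{k+1}f_i(x)\xi^i,\qquad\Lip f_i\lesssim K|J|^{1-i},
\end{equation}
where $g'=m$ and $g(0)=f_i(0)=0$. So Lemma~\ref{crude-lem} applies with $t\approx K+\sup_J|m|$. A non-negative model symbol on $I\times J$ extends to one on $\R\times J$, with the same twist, by
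\begin{equation}\label{ext-eq}
 a(\tilde x,\xi)-(x-\tilde x)g(\xi)+\Lambda|x-\tilde x|,\qquad\Lambda\ge\sup_J|g|.
\end{equation}

\begin{lem}\label{split-lem}
Let $a\ge0$ be a model symbol on $\R\times J$, and let $g_1$ be a polynomial such that $-\partial_x\partial_\xi a>g_1'>0$ on $\R\times J$. Then there is a symbol $a_1=V_1(x)+p_1(\xi)-xg_1(\xi)$ with $0\le a_1\le a$, where $V_1$ is convex, $V_1'\in g_1(J)$ and $p_1$ is continuous.
\end{lem}
\begin{proof}
After subtracting $\min_Ja(x,\cdot)$, one can choose $\theta(x)\in J$ with $a(x,\theta(x))=0$. Since $\partial_x\partial_\xi a<0$, the function $\theta$ is non-decreasing. For almost every $x$ one has $(\partial_xa)(x,\theta(x))=0$, so
\[
 \partial_xa(x,\xi)=\int_\xi^{\theta(x)}-\partial_x\partial_\xi a(x,\xi')\,d\xi' .
\]
Let $V_1'=g_1\circ\theta$. For fixed $\xi$, the convex function $\Phi(x)=V_1(x)-xg_1(\xi)$ then has a derivative with the same sign as $\partial_xa(x,\xi)$, and with no larger modulus. So along a descent of $\Phi$, the function $a(\cdot,\xi)\ge0$ decreases at least as much. Hence $\Phi(x)-\inf\Phi\le a(x,\xi)$. Take $p_1(\xi)=-\inf\Phi$. This is a finite, convex and lower semi-continuous function of $g_1(\xi)$, so it is continuous.
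\end{proof}

\begin{cor}\label{twist-cor}
Let $a\ge0$ be a model symbol on $I\times J$ with twist $m$. Let $t=K+\sup_J|m|$ and $\omega=|m'||J|$. If $u$ lives on $I$ and has spectrum in $J$, then
\[
 q(a,u)\gtrsim-K(K+\omega^2/t)\|u\|^2 .
\]
\end{cor}
\begin{proof}
If $t\lesssim K+\omega$, then $t\lesssim K+\omega^2/t$ and Lemma~\ref{crude-lem} suffices. Otherwise one can assume $m>0$, by a reflection, and apply \eqref{ext-eq} and Lemma~\ref{split-lem} with $g_1'=m-CK\approx t$. Proposition~\ref{flow-prop} gives $q(a_1,u)\gtrsim-t(\omega/t)^2\|u\|^2$. The remainder $a-a_1\ge0$ has twist $0$, so Lemma~\ref{crude-lem} bounds its form from below by $-CK^2\|u\|^2$.
\end{proof}

\section{The critical order on the line}\label{line-sect}
When $|m'|=1$, Corollary~\ref{twist-cor} is only useful on intervals $J$ of length about $\sqrt t$. Longer intervals require information on the set where the symbol is small.

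\subsection{Symbols with narrow wells}
\begin{prop}\label{thin-prop}
Let $\alpha\ge0$ be continuous on $\R\times J$ and $1$-Lipschitz in $x$. Suppose that
\begin{equation}\label{alpha-eq}
 1+\alpha(x,\xi)\gtrsim\dist(\xi,Z(x))
\end{equation}
for certain non-empty sets $Z(x)\subset\R$ with at most $k+2$ points. Let $a$ be a model symbol on $\R\times J$ with twist $m$, where $|m'|\le1$, and suppose $a\gtrsim t\alpha$ for $t=K+|J|+\sup_J|m|$. Then $q(a,u)\gtrsim-K^4\|u\|^2$ if $u$ has spectrum in $J$ and lives on some interval.
\end{prop}
\begin{proof}
Let $W=|J|$. For $W\le K$, Corollary~\ref{twist-cor} applies. So it suffices to reduce, for $W>K$ and at the cost $CK^4$, to intervals of length $2W/K$; this needs only be done a bounded number of times.

First one can arrange that $a\ge cW\alpha$ and $|m|\lesssim W$. This is clear if $t\lesssim W$. Otherwise assume $m>0$ and use Lemma~\ref{split-lem} with the constant $g_1'=\min_Jm-CK$. Then $q(a_1,u)\ge0$ by Proposition~\ref{flow-prop}, so $a$ can be replaced by $a-(1-W/t)a_1\ge(W/t)a$, whose twist is $O(W)$.

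Next subtract $\min_J(a-cW\alpha)(x,\cdot)\ge0$ from $a$. In \eqref{model-eq} one then has
\[
 V(x)=\max_{\xi\in J}\bigl(xg(\xi)-p(\xi)+cW\alpha(x,\xi)-\textstyle\sum f_i(x)\xi^i\bigr).
\]
If $\xi$ is a maximiser at $x$, then $V(y)\ge V(x)+(y-x)g(\xi)-CKW|y-x|$ for all $y$. As $|g|\lesssim W^2$, this shows that $|V'|\lesssim W^2$, and that $V'(x)\ge V'(y)-CKW$ for almost all $x>y$. Taking $V_1'(x)=\operatorname{ess\,sup}_{y\le x}V'(y)$, one gets
\begin{equation}\label{V12-eq}
 V=V_1+V_2,\qquad V_1''\ge0,\qquad\textstyle\int V_1''\lesssim W^2,\qquad\Lip V_2\lesssim KW.
\end{equation}

One may assume $q(a,u)\le0$. This implies
\begin{equation}\label{sup-eq}
 \|u\|_\infty^2\lesssim K^2\|u\|^2.
\end{equation}
To see this, fix $x_0$ and take a translate $\varphi$ of a fixed bump function, with $0\le\varphi\le1$, $\varphi(x_0)=1$ and support in $|x-x_0|\le1$. For a small $c'$, the Lipschitz function $\pi(\xi)=(c'\dist(\xi,Z(x_0))-2)_+$ fulfils $\varphi^2\pi\le\alpha$. Lemma~\ref{crude-lem} for $a-cW\varphi^2\pi$ gives $q(\varphi^2\pi,u)\lesssim K\|u\|^2$. Since $[\varphi,\pi(D)]$ is bounded, it follows that $\int(1+\pi)|\widehat{\varphi u}|^2d\xi\lesssim K\|u\|^2$. Now $\widehat{\varphi u}$ is negligible where $\dist(\xi,J)\ge K$, and the integral of $(1+\pi)^{-1}$ over the remaining set is $O(\log(1/h))$. So \eqref{sup-eq} results from Fourier inversion and the Cauchy--Schwarz inequality.

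Finally make a $\xi$-cut of width $W/K$. The convolution in \eqref{cut-eq} leaves $p-xg$ unchanged. It changes $V_1$ by $O(K^2)$ in $L_1$, by \eqref{V12-eq}, and it changes the operators $V_2$ and $f_i(x)D^i$ by $O(K^2)$ in norm. In view of \eqref{sup-eq} the cost is $CK^4$. The hypotheses hold on the new intervals, for there the number $t$ is $O(W)$.
\end{proof}

\subsection{Polynomial symbols}
\begin{prop}\label{poly-prop}
Let $a\ge0$ be a model symbol on $I\times J$ which is a polynomial in $\xi$ of degree at most $k+1$. Suppose its twist fulfils $|m'|=1$, that $|I|\ge K$, and that
\begin{equation}\label{growth-eq}
 \sup_{\xi\in J}a(x,\xi)\gtrsim|J|^k\quad\text{for every }x\in I.
\end{equation}
If $u$ lives on $I$ and has spectrum in $\frac14J$, then $q(a,u)\gtrsim-K^4\|u\|^2$.
\end{prop}
\begin{proof}
Let $t=K+|J|+\sup_J|m|$, which is $\approx K+\sup_J|m|$. If $|J|^2\le K^3t$, Corollary~\ref{twist-cor} applies. So assume that $W:=K\sqrt t\le K^{-1/2}|J|$. It will be shown that either Proposition~\ref{thin-prop} applies, or one of the intervals $I$, $J$ can be shortened.

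\emph{Step 1: the roots.} The zeros of $a(x,\cdot)$ in the open disc with diameter $J$ form conjugate pairs or double real zeros, so there are at most $k/2$ pairs. The remaining factor has essentially constant size on $\frac34J$, and is essentially no larger on $J$. Missing pairs may be supplied by points at distance $|J|$ from $J$. This gives $z_1,\dots,z_{k/2}\in\C$ and $\lambda>0$, all depending on $x$, such that for $\xi\in\frac34J$
\begin{equation}\label{roots-eq}
 a(x,\xi)\approx\lambda\prod_i|\xi-z_i|^2,\qquad|\partial_\xi^2a(x,\xi)|\lesssim\lambda\max_i|\xi-z_i|^{k-2}.
\end{equation}
By \eqref{growth-eq}, $\lambda\gtrsim1$. Call $x$ \emph{flat} if all $z_i$ are within distance $W$ of one point of $\frac12J$.

\emph{Step 2: no point of $I$ is flat.} Let $Z_x=\{\Re z_1,\dots,\Re z_{k/2}\}$. For $\xi\in\frac12J$ one has $|\xi-z_i|>W$ for some $i$, so $a\gtrsim W^2\dist(\xi,Z_x)^{k-2}$. Since $k\ge4$,
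\begin{equation}\label{narrow-eq}
 a(x,\xi)\ge t(\dist(\xi,Z_x)^2-1)\quad\text{on }I\times\tfrac12J.
\end{equation}
Define $\alpha(x,\xi)=\min_{y\in I}(a(y,\xi)/t+|x-y|)$. The extension \eqref{ext-eq} with $\Lambda=t+\sup|g|$ fulfils $a\ge t\alpha$. So Proposition~\ref{thin-prop} applies on $\frac12J$ once \eqref{alpha-eq} is verified, and it is enough to do so for $x\in I$.

Let $Z(x)$ consist of the end points of $\frac12J$ and, unless $a(x,\cdot)$ is constant, the real parts of the zeros of $\partial_\xi a(x,\cdot)$. Given $\xi$, let $d=\dist(\xi,Z(x))$ and $A=1+\alpha(x,\xi)$. Choose $y\in I$ with $a(y,\xi)\le tA$ and $|x-y|\le A$. On $S=[\xi-\frac d2,\xi+\frac d2]$ the polynomial $\partial_\xi a(x,\cdot)$ has constant sign and modulus $\approx B$, say, and it differs from $\partial_\xi a(y,\cdot)$ by $O(tA)$.

If $B\ge CtA$ for a large $C$, then $a(y,\cdot)$ drops by $\gtrsim Bd$ from $\xi$ to one end point of $S$. As $a\ge0$, this gives $d\lesssim1$. Otherwise $a(y,\cdot)\lesssim tA(1+d)$ on $S$. Since $S$ contains a point at distance $\gtrsim d$ from $Z_y$, \eqref{narrow-eq} gives $d^2\lesssim A(1+d)$. In both cases $d\lesssim A$, which is \eqref{alpha-eq}.

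\emph{Step 3: shortening of $I$.} If there is a flat point, translate so that it is $x=0$, with $0\in\frac12J$ and all $|z_i|\le W$. Let $\lambda$ be the number attached to it, and set
\[
 L=|I|,\qquad R=\max\bigl(W,(tL/\lambda)^{1/(k-1)}\bigr).
\]
By \eqref{roots-eq}, there is a constant $C_0$ such that for $x\in I$, $\xi\in\frac34J$ and $|\xi|\ge C_0R$,
\begin{equation}\label{barrier-eq}
 a(x,\xi)-a(x,0)\ge a(0,\xi)-a(0,0)-CtL|\xi|\ge c\lambda|\xi|^k .
\end{equation}
One may assume $q(a,u)\le0$. Lemma~\ref{crude-lem} for $a-c\lambda(|\xi|^k-(C_0R)^k)_+$ then gives
\begin{equation}\label{moment-eq}
 \scal{|D|^ku}{u}\lesssim(R^k+Kt)\|u\|^2\lesssim R^k\|u\|^2 .
\end{equation}

Suppose $R>W$, so that $L=\lambda R^{k-1}/t\gtrsim K^3$. Make an $x$-cut of length $L/K^2$, and use \eqref{model-eq} with $p=a(0,\cdot)$. By \eqref{roots-eq} and \eqref{moment-eq}, the cost due to $p$ is at most a constant times
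\[
 K^4L^{-2}\lambda R^{k-2}=K^4t^2/(\lambda R^k)\lesssim1 .
\]
The term $xg$ costs $CK^4/L$. The sum in \eqref{model-eq} has a $\xi$-derivative of size $KL$, so it costs $CK^3$. The non-negligible pieces live on subintervals of $I$ of length $L/K\ge K$, and the spectrum has grown by at most $1$. Now start again with these subintervals. After a bounded number of repetitions, during which the spectrum stays in $\frac12J$, one reaches Step~2 or the case $R=W$.

\emph{Step 4: shortening of $J$ when $R=W$.} Subtract $\min_{\frac34J}a(x,\cdot)$ from $a$. By \eqref{barrier-eq} this minimum is attained for $|\xi|\le C_0W$, so afterwards $\Lip V\lesssim tW$ in \eqref{model-eq}. Moreover $a\ge P$ when $\xi\in\frac34J$ and $|\xi|\ge C_0W$, for a number $P\approx W^k\ge K^4t^2$.

Let $r_j=2^jC_0W$ and $M_j=\|1_{\{|\xi|\ge r_j\}}(D)u\|^2$. Since $t=O(h^{-C})$, there is a bounded $j\ge1$ for which
\begin{equation}\label{pigeon-eq}
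 M_j\le KM_{j+1}\quad\text{or}\quad M_j\le t^{-2}\|u\|^2 .
\end{equation}
Dilate a fixed smooth partition $\chi_1^2+\chi_2^2=1$ so that $\chi_1=1$ for $|\xi|\le r_j$ and $\chi_1=0$ for $|\xi|\ge r_{j+1}$. Put $u_l=\chi_l(D)u$. For a function $f(x)$, the operator
\[
 f-\sum_l\chi_l(D)f\chi_l(D)=\tfrac12\sum_l[\chi_l(D),[\chi_l(D),f]]
\]
has norm $O(\Lip f/W)$. It vanishes for $f=x$, and its sesquilinear form vanishes on pairs of functions with spectra in $[-r_j,r_j]$. Since $\|D^iu\|\lesssim|J|^{i-1}W\|u\|$ by \eqref{moment-eq}, it follows from \eqref{model-eq} that
\[
 q(a,u)\ge q(a,u_1)+q(a,u_2)-Ct\|u\|\sqrt{M_j}-CK\|u\|^2 .
\]
Apply Lemma~\ref{crude-lem} to $a-\pi(\xi)$, where $\pi$ is continuous with values in $[0,P]$, equal to $0$ for $|\xi|\le r_0$ and to $P$ for $|\xi|\ge r_1$. This gives $q(a,u_2)\ge(P-CKt)\|u_2\|^2\ge\frac12PM_{j+1}$. By \eqref{pigeon-eq}, therefore,
\[
 q(a,u)\ge q(a,u_1)-CK\|u\|^2 .
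\]
Here $u_1$ lives on $I$, and all hypotheses hold for $u_1$ and $J_1=[-4r_{j+1},4r_{j+1}]\subset\frac34J$; in particular \eqref{growth-eq} holds because $P\approx|J_1|^k$. As $K\le|J_1|\lesssim K^{-1/2}|J|$, the whole procedure ends after a bounded number of rounds.
\end{proof}

\subsection{General symbols}
The left end point of the step of $\Gamma$ at height $k/(k-1)$ is
\[
 s_k=\frac{k(k+2)}{k^2-2},\qquad\text{for which}\quad\frac{k-1}k-\frac1{s_k}=\frac1{k+2}.
\]

\begin{prop}\label{peak-prop}
For $n=1$ and even $k\ge4$, $L(s_k,\gamma)$ holds for every $\gamma<k/(k-1)$.
\end{prop}
\begin{proof}
Write $s=s_k$, and set
\[
 E=h^{k/(k-1)},\quad\varepsilon=E/h=E^{1/k},\quad\kappa=E^{1/(k+1)},\quad w=E^{1/(k+2)} .
\]
Direct calculation shows that
\begin{equation}\label{scales-eq}
 (h/w)^s=E,\qquad\bigl(h\sqrt{\kappa/E}\bigr)^{s-1}=\varepsilon .
\end{equation}
Also $h/(\kappa\sqrt E)$, $w^2/\varepsilon$, $\varepsilon/\kappa$, $h/\kappa^2$ and $h/(\kappa w^2)$ are positive powers of $h$. As $\eta$ is arbitrarily small, it suffices to prove $q_h(a,u)\gtrsim-K^4E\|u\|^2$. Repeated use is made of the inequality
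\begin{equation}\label{Glaeser-eq}
 |\partial_xa|\lesssim a^{1-1/s},
\end{equation}
which follows from $0\le a+r\partial_xa+C|r|^s$ for $r\in\R$.

\emph{Step 1: localisation.} A $\xi$-cut of width $w$ and an $x$-cut of length $h/\sqrt E$ cost $CE$. So assume that $u$ lives on an interval $I_0$ of length $Kh/\sqrt E=o(\kappa)$ and has spectrum in $[-2w,2w]$. Let $J=[-20w,20w]$. If $a\ge K^2h$ on $I_0\times J$, then $q_h(a,u)\ge0$ by \eqref{series-eq} and Lemma~\ref{crude-lem}.

Otherwise take $(y,\nu)\in I_0\times J$ with $a(y,\nu)\le K^2h\le\kappa^2$, and put $P=\max(\kappa,\partial_\xi^2a(y,\nu))$. Taylor's formula and the non-negativity of $a(y,\cdot)$ at $\nu\pm\sqrt P$ and $\nu\pm2\sqrt P$ give $|\partial_\xi^2a(y,\nu)|\lesssim P$ and $|\partial_\xi^3a(y,\nu)|\lesssim\sqrt P$. So on any fixed dilate of $I_0\times J$,
\begin{equation}\label{P-eq}
 |\partial_\xi^2a-\partial_\xi^2a(y,\nu)|+w|\partial_\xi^3a|+w^2|\partial_\xi^4a|=o(P).
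\end{equation}
By \eqref{opbound-eq}, another $x$-cut of length $\ell=h\sqrt{P/E}$ costs $CE$. Now $u$ lives on an interval $I$ of length $K\ell$ and has spectrum in $\frac14J$.

\emph{Step 2: the case $P>\kappa$.} As before one can assume that $a(y',\nu')\le K^2h$ at some point $(y',\nu')\in I\times J$. Let $S=Pw^2$ and
\[
 A(X,\Xi)=S^{-1}a(y'+S^{1/s}X,\nu'+w\Xi),\qquad|X|\le1,\ |\Xi|\le40 .
\]
Then $A(0,0)=o(1)$, and $\partial_\Xi^2A(0,\Xi)=1+o(1)$ by \eqref{P-eq}. Since $A\ge0$, it follows that $\partial_\Xi A(0,0)=o(1)$ and that $A(0,\cdot)$ is bounded. So is $\partial_XA(0,\cdot)$, by \eqref{Glaeser-eq}. Their derivatives of order at least $4$ are bounded because $w^4\le S$, and the lower ones by interpolation. Hence every $\partial_\Xi^jA$ is bounded in $C^s$ with respect to $X$.

For $|X|\le c$ the function $A(X,\cdot)$ is therefore uniformly convex, with a minimum at a point $\theta(X)$ near $0$. The function $\theta$ is bounded in $C^s$ by the implicit function theorem. Thus $A=A(X,\theta(X))+b^2$, where the first term is non-negative and
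\[
 b=(\Xi-\theta)\Bigl(\int_0^1(1-r)\,\partial_\Xi^2A(X,\theta+r(\Xi-\theta))\,dr\Bigr)^{1/2}
\]
is $s$-bounded after a cut-off. On $I$ one has $|X|\le K(E/S)^{1/s-1/2}=o(1)$, and in the new variables $h$ is replaced by $(E/S)^{1/s}$. So Lemma~\ref{square-lem} gives $q_h(a,u)\gtrsim-E\|u\|^2$.

\emph{Step 3: the case $P=\kappa$.} Now $|I|^{s-1}\le K\varepsilon$ by \eqref{scales-eq}. Assume $0\in I$, and let $\mu=-\partial_x\partial_\xi^2a(0,0)$. For a constant $m_0$,
\[
 -\partial_x\partial_\xi a=m_0+\mu\xi+O(K\varepsilon)\quad\text{on }I\times J.
\]
Let $T$ be the Taylor polynomial of $a$ in $\xi$ at $0$, of degree $k+1$. Since $w^{k+2}=E$, one may by \eqref{opbound-eq} replace $a$ with $T+CE$, which is non-negative on $I\times J$. For $r>0$, the substitution $\xi=r\Xi$, $x=hX/r$ turns $q_h$ into $q$. It also turns $(T+CE)/E$ into a model symbol with twist $(m_0+\mu r\Xi)/\varepsilon$.

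If $|\mu|w\le K\varepsilon$, take $r=w$. Then the twist varies by $O(K)$, and Corollary~\ref{twist-cor} finishes the proof.

If $|\mu|w>K\varepsilon$, take $r=\varepsilon/|\mu|$. The new length of $I$ is $\gtrsim K\varepsilon\sqrt{\kappa/E}$, which is much larger than $K$. So Proposition~\ref{poly-prop} finishes the proof, provided \eqref{growth-eq} holds. As $E=\varepsilon^k$, this amounts to
\begin{equation}\label{key-eq}
 \sup_{\xi\in J}|T(x,\xi)|\gtrsim(|\mu|w)^k\quad\text{for }x\in I.
\end{equation}

To prove \eqref{key-eq}, let $w_1=c_1|\mu|^{k/2}$ for a small constant $c_1$. Then $w_1\ge w$, because $|\mu|>K\varepsilon/w=Kw^{2/k}$. Moreover $|\partial_x\partial_\xi^2a|\ge|\mu|/2$ on $I\times[-w_1,w_1]$, so $\sup_{|\xi|\le w_1}|\partial_xa(x,\xi)|\gtrsim|\mu|w_1^2$. By \eqref{Glaeser-eq}, with a constant independent of $c_1$,
\begin{equation}\label{w1-eq}
 \sup_{|\xi|\le w_1}a(x,\xi)\gtrsim(|\mu|w_1^2)^{s/(s-1)}=c_1^{-(k+2)/(k+1)}w_1^{k+2}.
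\end{equation}
Write $T=\sum a_i(x)\xi^i$. Since $k+1$ is odd and $a(x,\pm w_1)\ge0$,
\[
 |a_{k+1}|w_1^{k+1}\le\sum_{i\le k}|a_i|w_1^i+Cw_1^{k+2}.
\]
For small $c_1$, \eqref{w1-eq} therefore forces $|a_i(x)|\gtrsim w_1^{k+2-i}$ for some $i\le k$. Then $|a_i(x)|w^i\gtrsim w_1^2w^k\approx(|\mu|w)^k$, which gives \eqref{key-eq}.
\end{proof}

\begin{thm}\label{line-thm}
For $1<s\le4$ one has $\gamma_1(s)=\Gamma(s)$, with $\Gamma$ as in \eqref{Gamma-eq}. That is, on the line \eqref{FP-eq} holds for all non-negative $a\in C^sS^d$ if $d<\Gamma(s)$, and it fails for some such $a$ if $d>\Gamma(s)$. For $2\le s\le4$ the same is true in every dimension.
\end{thm}
\begin{proof}
The upper bound is Proposition~\ref{Airy-prop}. Let $k$ be as in \eqref{Gamma-eq}, and suppose $k\ge4$. Proposition~\ref{peak-prop} gives $L(s,\gamma)$ for $\gamma<k/(k-1)$ when $s\ge s_k$. For $s<s_k$ it gives, by Lemma~\ref{smooth-lem}, $L(s,\gamma)$ whenever $\frac1\gamma>\frac1s+\frac1{k+2}$. As $\Gamma(s)<s$, Lemma~\ref{dyadic-lem} shows that $\gamma_1(s)\ge\Gamma(s)$.

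For $2\le s\le4$ it remains to recall how \eqref{known-eq} is obtained. If $b\ge0$ is smooth on $\R^{2n}$ and its derivatives of order at least $4$ are bounded, then its Weyl operator has a lower bound depending only on these bounds; see \cite{Bon99} or \cite{LM,Bou}. The same holds for $\Re b(x,D)$, since the difference has a symbol in $S^0_{0,0}$. Apply this to $h^{-2}a_\ell(\sqrt hx,\sqrt h\xi)$, with $a_\ell$ as in the proof of Lemma~\ref{smooth-lem} for $s=4$ and $\ell=\sqrt h$. This gives $L(4,2)$, and Lemmas~\ref{smooth-lem} and~\ref{dyadic-lem} give \eqref{known-eq}.
\end{proof}

\section{Lower bounds in every dimension}\label{dim-sect}
The matrix $M$ in \eqref{Young-eq} may have non-real eigenvalues. To cover these, the unitary group in Proposition~\ref{flow-prop} is replaced by a family of isometries in complex coordinates.

\subsection{Young's inequality for operators}
Identify $\R^{2n}$ with $\C^n$, writing $z_j$ and $\zeta_j$ for the coordinates of $x$ and $\xi$, so that $x\cdot\xi=\Re\sum z_j\bar\zeta_j$. Given $\lambda_j\ne0$ with $\Im\lambda_j\ge0$, let $\omega$ be the diagonal matrix with entries $\omega_j=\bar\lambda_j/|\lambda_j|$, and put
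\[
 B(x,\xi)=\Re\sum\lambda_jz_j\bar\zeta_j,\qquad Q(x)=\tfrac12\sum|\lambda_j||z_j|^2.
\]
Then
\begin{equation}\label{Q-eq}
 Q(x-\tau\omega\xi)=Q(x)-\tau B(x,\xi)+\tau^2Q(\xi).
\end{equation}
For $\hat u\in C_0^\infty$ and $\tau\ge0$, let $U_\tau u$ be the sequence $(m_\alpha(D)u)_{\alpha\in\mathbb N_0^n}$, where
\[
 m_\alpha(\xi)=\prod_j\frac{(-\tau\Im\omega_j)^{\alpha_j/2}}{\sqrt{\alpha_j!}}\,\zeta_j^{\alpha_j}e^{-\im\tau\omega_j|\zeta_j|^2/2}.
\]
Summation of the exponential series gives $\sum m_\alpha(\xi)\overline{m_\alpha(\xi')}=e^{\tau\Phi(\xi,\xi')}$, with
\[
 \Phi(\xi,\xi')=-\tfrac\im2\sum_j\bigl(\omega_j\zeta_j(\bar\zeta_j-\bar\zeta_j')+\bar\omega_j\bar\zeta_j'(\zeta_j-\zeta_j')\bigr).
\]
So $U_\tau$ is an isometry into $L_2(\R^{2n};\ell_2)$ that commutes with Fourier multipliers. The form $q$ is summed over the components, and $\rho_\tau=|U_\tau u|^2_{\ell_2}$. With $Z_j=\zeta_j(D)$, the expression for $\Phi$ shows that for Lipschitz functions $f$,
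\begin{equation}\label{U-eq}
 \frac d{d\tau}\scal{fU_\tau v}{U_\tau u}=\sum_j\omega_j\scal{(\partial_{z_j}f)Z_jU_\tau v}{U_\tau u}+\sum_j\bar\omega_j\scal{(\partial_{\bar z_j}f)U_\tau v}{Z_jU_\tau u}.
\end{equation}
This extends to $f$ with polynomially bounded gradient. Taking $f=z_j$ and $f=\bar z_j$ one finds
\begin{equation}\label{B-eq}
 q(B,U_\tau u)=q(B,u)+2\tau\scal{Q(D)u}{u}.
\end{equation}

Let $V$ be the sum of a Lipschitz function and a non-negative quadratic form. The Hopf--Lax function $V_\tau(x)=\min_y(V(y)+Q(x-y)/\tau)$ is locally Lipschitz for $\tau\ge0$, with polynomial bounds in $x$. It solves $\partial_\tau V_\tau=-\sum2|\partial_{z_j}V_\tau|^2/|\lambda_j|$ almost everywhere. So \eqref{U-eq} and the Cauchy--Schwarz inequality give $\frac d{d\tau}\int V_\tau\rho_\tau\,dx\le\scal{Q(D)u}{u}$, whence
\begin{equation}\label{HL-eq}
 \int V_\tau\rho_\tau\,dx\le\int V|u|^2dx+\tau\scal{Q(D)u}{u}.
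\end{equation}

A symbol $a$ on $\Rn\times\Rn$ with the bilinear term $-Mx\cdot\xi$ is brought into this framework by \emph{doubling}. One passes to $a(x',\xi')+a(x'',\xi'')$ and $u\otimes u$, which doubles $q(a,u)/\|u\|^2$. With $z=x'+\im x''$ and $\zeta=\xi'+\im\xi''$, the bilinear term becomes $-\Re\sum(Mz)_j\bar\zeta_j$. A substitution $z=Pz'$, $\zeta=(P^*)^{-1}\zeta'$ replaces $M$ by $P^{-1}MP$, for any complex invertible $P$. Conjugation of the pair $(z_j,\zeta_j)$ conjugates the $j$th diagonal entry.

\begin{prop}\label{Young-prop}
Let $M$ be a real $n\times n$-matrix, $V$ a Lipschitz function, and $p$ continuous on a compact set $S\subset\Rn$. If $a=V(x)+p(\xi)-Mx\cdot\xi\ge0$ on $\Rn\times S$, then $q(a,u)\ge0$ for all $u\in\mathcal S$ with spectrum in $S$.
\end{prop}
\begin{proof}
Given $\delta>0$, choose an invertible real $M'$ close to $M$ and diagonalisable over $\C$. The function $\sup_x(M'x\cdot\xi-V(x)-\delta|x|^2)$ is continuous, of quadratic growth, and at most $p+\delta$ on $S$. Use it in place of $p$, with $V+\delta|x|^2$ and $M'$ in place of $V$ and $M$. After doubling, it then suffices to treat a symbol $V+p-B$ that is non-negative everywhere, with $V$ as in \eqref{HL-eq} and $p$ of quadratic growth.

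Since $Q(x-y)\ge Q(x)-B(y,\bar\omega x)$, one has $V_\tau(x)\ge Q(x)/\tau-p(\bar\omega x/\tau)$. The symbol in \eqref{Q-eq} is a sum of squares of real linear forms, so its form $q$ is non-negative. Together with \eqref{B-eq} this gives
\[
 \frac1\tau\int Q\rho_\tau\,dx\ge q(B,u)+\tau\scal{Q(D)u}{u}.
\]
Now \eqref{HL-eq} yields $\int V|u|^2dx\ge q(B,u)-\int p(\bar\omega x/\tau)\rho_\tau\,dx$. Finally,
\[
 \int e^{-\im\theta\cdot x/\tau}\rho_\tau\,dx=(2\pi)^{-2n}\int e^{\tau\Phi(\xi+\theta/\tau,\xi)}\hat u(\xi+\tfrac\theta\tau)\overline{\hat u(\xi)}\,d\xi
 \longrightarrow(2\pi)^{-2n}\int e^{-\im\theta\cdot\omega\xi}|\hat u|^2d\xi
\]
for $\tau\to\infty$, locally uniformly with all $\theta$-derivatives. So the distribution of $\bar\omega x/\tau$ tends to that of $\xi$, with all moments, and $\int p(\bar\omega x/\tau)\rho_\tau\,dx\to\scal{p(D)u}{u}$.
\end{proof}

\subsection{Perturbation of the bilinear term}
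\begin{prop}\label{pert-prop}
Let $V$, $p$, $S$ and $M$ be as in Proposition~\ref{Young-prop}, with $\|M\|\le1$. Let $r=\sum f_i(x)g_i(\xi)$, where
\[
 \sum\Lip f_i\Lip g_i\le\varepsilon\le1,\qquad\diam S\cdot\sum\|f_i\|_\infty\Lip g_i\le\Lambda .
\]
If $a=V+p-Mx\cdot\xi+r\ge0$ on $\Rn\times S$, then for $u\in\mathcal S$ with spectrum in $S$,
\[
 q(a,u)\ge-C_n\,\varepsilon^{1/(2n)}\log(2+\Lambda/\varepsilon)\|u\|^2 .
\]
\end{prop}
\begin{proof}
Let $\delta=\varepsilon^{1/n}$. After doubling, make $M$ upper triangular by a unitary matrix and conjugate by $\operatorname{diag}(1,\delta,\dots,\delta^{n-1})$. The off-diagonal entries become $O(\delta)$, while $\varepsilon$ and $\Lambda$ are multiplied by at most $C\delta^{1-n}$. Move the diagonal entries by $O(\delta)$ so that $|\lambda_j|\ge\delta$. Then $a=V+p-B+r$, where the new $r$ includes a bilinear term and has $\sum\Lip f_i\Lip g_i\le C\delta$.

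Keep $B$ and $r$ fixed. Let $e(w)$ be the best constant in $q(a,u)\ge-e(w)\|u\|^2$, taken over all $V$, $p$ and compact subsets $S'$ of the new $S$ for which $\diam S'\le w$, $\supp\hat u\subset S'$ and $a\ge0$ on $\R^{2n}\times S'$. When $w$ has been halved $C\log(2+\Lambda/\varepsilon)$ times, starting from $\diam S$, the non-bilinear part of $r$ is a function of $x$ plus a remainder that is $O(\delta)$, both pointwise and as an operator. Then $e(w)\le C\delta$ by Proposition~\ref{Young-prop}. So it remains to show that
\begin{equation}\label{rec-eq}
 e(w)\le e(w/2)+C\sqrt\delta .
\end{equation}

One may assume that $0\in S'$ and $g_i(0)=0$, so that $\sum\Lip f_i\sup_{S'}|g_i|\le C\delta w$. Set
\[
 \tau=\frac1{\sqrt\delta\,w^2},\qquad a_\tau=V_\tau(x)+p(\xi)+\tau Q(\xi)-B+r .
\]
By \eqref{U-eq}, $|q(r,U_\tau u)-q(r,u)|\le C\tau\delta w^2\|u\|^2$. So \eqref{B-eq} and \eqref{HL-eq} give
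\[
 q(a,u)\ge q(a_\tau,U_\tau u)-C\sqrt\delta\|u\|^2 .
\]
For $\xi\in S'$ it follows from \eqref{Q-eq} that
\begin{align*}
 a_\tau(x,\xi)&=\min_y\bigl(a(y,\xi)+Q(x-y-\tau\omega\xi)/\tau+r(x,\xi)-r(y,\xi)\bigr)\\
 &\ge\min_{d\ge0}\bigl(\delta d^2/2\tau-C\delta w(d+\tau w)\bigr)\ge-C\sqrt\delta .
\end{align*}
Now make a $\xi$-cut of width $w/4$ in each component of $U_\tau u$. Since $V_\tau-Q/\tau$ is concave, the convolution in \eqref{cut-eq} raises $V_\tau$ by at most $C/(\tau w^2)=C\sqrt\delta$. It leaves $B$ unchanged, and $r$ costs $C\delta$. The definition of $e(w/2)$ applies to the pieces and the symbol $a_\tau+C\sqrt\delta$. This proves \eqref{rec-eq}.
\end{proof}

\begin{thm}\label{dim-thm}
The bounds \eqref{alln-eq} hold for all $n\ge1$ and $1<s<2$. There are absolute constants $s_0>1$ and $C$ for which \eqref{dim-eq} holds.
\end{thm}
\begin{proof}
The upper bounds follow from Propositions~\ref{Airy-prop} and~\ref{high-prop}, using $\Gamma(s)<s$ for $n=1$. For the lower bounds, let
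\[
 \sigma=s-1,\qquad\gamma=1+\frac\sigma{4n+\sigma},\qquad\ell=h^{2n/(4n+\sigma)},\qquad w=\ell^\sigma .
\]
Then $(h/\ell)^2=hw^{1/(2n)}=h^\gamma$. Also $(h/w)^s\le h^\gamma$, for this amounts to $(2n-1)\sigma(1-\sigma)\ge0$. So for $s$-bounded $a\ge0$, a $\xi$-cut of width $w$ and an $x$-cut of length $\ell$ cost $Ch^\gamma$. After translations, $u$ lives on a ball $I$ of diameter $K\ell$ and has spectrum in a ball $J$ of radius $2w$, both centred at $0$.

With $-M$ the mixed Hessian of $a$ at the origin, write
\[
 a=a(x,0)+a(0,\xi)-a(0,0)-Mx\cdot\xi+r .
\]
On $I\times2J$ one has $|\nabla_x\partial_\xi^\beta r|\lesssim Kw^{2-|\beta|}$. So \eqref{series-eq} gives $r=\sum f_ig_i$ with $\sum\Lip f_i\Lip g_i\lesssim Kw$. Replace $a$ by
\[
 \tilde a=a(\tilde x,\xi)-M(x-\tilde x)\cdot\xi+C|x-\tilde x|,
\]
where $\tilde x$ is the point of $I$ nearest to $x$. This is non-negative on $\Rn\times J$. Proposition~\ref{pert-prop}, applied to $(Ch)^{-1}\tilde a(x,h\xi)$, gives
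\[
 q_h(a,u)\gtrsim-h(Kw)^{1/(2n)}\log(1/h)\|u\|^2\gtrsim-Kh^\gamma\|u\|^2 .
\]
Since $\eta$ is arbitrary, Lemma~\ref{dyadic-lem} shows that $\gamma_n(s)\ge\gamma$.
\end{proof}

\section{Consequences for type $1,1$-operators}\label{para-sect}
Let $\varphi_j$ be as in Lemma~\ref{dyadic-lem}, and let $\chi\in C_0^\infty(\{|\xi|<\frac18\})$ be real, even and equal to $1$ near $0$. The paradifferential symbol associated with $a\in C^sS^d$ is
\[
 a^\sharp(x,\xi)=\sum_j\varphi_j(\xi)^2\,\chi(2^{-j}D_x)a(x,\xi).
\]
It belongs to $S^d_{1,1}$ and fulfils the twisted diagonal condition, so $a^\sharp(x,D)$ is bounded $H^{r+d}\to H^r$ for all real $r$; see \cite{H88,J}. For these operators the critical order becomes a gain of derivatives, available for every $d$.

\begin{cor}
Let $1<s<2$ and $d\in\R$. Suppose that $\gamma<1+\frac{s-1}{4n+s-1}$, or that $n=1$ and $\gamma<\Gamma(s)$. Then every non-negative $a\in C^sS^d$ satisfies
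\begin{equation}\label{para-eq}
 \Re\scal{a^\sharp(x,D)u}{u}\ge-C\|u\|^2_{H^{(d-\gamma)/2}}\quad\text{for }u\in\mathcal S(\Rn).
\end{equation}
The inequality fails for some such $a$ if $\gamma>\Gamma(s)$. It also fails if $s\le s_0$ and $\gamma>1+C(s-1)/n$, with the constants of \eqref{dim-eq}.
\end{cor}
\begin{proof}
One has $|\partial_\xi^\beta(a-a^\sharp)|\le C_\beta\ang{\xi}^{d-s-|\beta|}$. So $a^\sharp+C\ang{\xi}^{d-s}$ is a non-negative element of $C^sS^d$, and the proof of Lemma~\ref{dyadic-lem} applies to it. For this symbol $R_j$ only connects frequencies with $\ang{\xi}\approx2^j$. Hence $\sum|\scal{R_ju}{u}|\le C\|u\|^2_{H^{(d-s)/2}}$, and \eqref{para-eq} follows from \eqref{diag-eq}.

Conversely, let $\gamma_0<s$ be the smaller of the applicable upper bounds. Section~\ref{cex-sect} provides $a$ and $v_j$, as in the proof of Lemma~\ref{transfer-lem}, with $q(a,v_j)\le-c2^{j(d-\gamma_0)}$. By \eqref{opbound-eq}, $q(a-a^\sharp,v_j)=O(2^{j(d-s)})$. Since $\|v_j\|^2_{H^{(d-\gamma)/2}}\approx2^{j(d-\gamma)}$, \eqref{para-eq} fails for $\gamma>\gamma_0$.
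\end{proof}

\end{document}
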